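\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,textwidth=15.5cm,textheight=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\dom}{\mathscr D}
\newcommand{\U}{\mathscr U}
\newcommand{\cB}{\mathfrak B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\PP}{\mathbb P}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}
\newcommand{\DN}{\mathsf N}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Plasma-vacuum interfaces in a rotating field]{Well-Posedness of the Plasma-Vacuum Interface Problem without the Taylor Sign and Non-Collinearity Conditions}
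\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary problem for the three-dimensional incompressible ideal MHD equations with a vacuum magnetic field is locally well-posed in $C^\infty$ under a condition that does not involve the pressure. Wherever the plasma and vacuum fields are collinear, the vacuum field must turn, relative to the plasma, faster than it is sheared along the plasma field. This includes the non-collinear case. It also includes flows for which the Taylor sign condition and the non-collinearity condition both fail at every point and every time, so that every frozen coefficient problem is ill-posed. For a toroidal plasma, every smooth initial state becomes well-posed when a suitable confining field is rotated fast enough. For the cylindrical pinch the condition is also necessary.
\end{abstract}

\maketitle
\tableofcontents

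\section{Introduction}

This paper is concerned with the ideal incompressible magnetohydrodynamics (MHD) equations
\begin{subequations}\label{mhd}
\begin{align}
&D_tv+\nb P=B\cdot\nb B &&\text{in }\Omega_t,\\
&D_tB=B\cdot\nb v &&\text{in }\Omega_t,\\
&\dv v=0,\quad \dv B=0 &&\text{in }\Omega_t,
\end{align}
\end{subequations}
for a plasma that is separated from a rigid wall by vacuum. Here $v$ is the velocity, $B$ the magnetic field, $P$ the sum of the fluid and magnetic pressures, and $D_t=\D_t+v\cdot\nb$. The unknown region $\Omega_t$ is smooth and connected, and its closure lies in a fixed smooth bounded container $\dom$. The ambient space is $\R^3$, possibly made periodic in one or two directions. Each component of the vacuum region $\Omega^v_t=\dom\setminus\overline{\Omega_t}$ is assumed to reach the wall $\D\dom$. The vacuum field $H$ satisfies
\begin{equation}\label{vac}
H=H_*+\nb\varphi,\quad \dv H=0\quad\text{in }\Omega_t^v,\qquad \varphi=0\quad\text{on }\D\dom,
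\end{equation}
where $H_*(t,x)$ is a given smooth curl-free field defined near $\overline{\Omega_0^v}$. Thus $H$ is curl-free, and $H_*$ prescribes its circulations and the current on the wall, as in \cite{SWZ,LX}. On the interface $\Gamma_t=\D\Omega_t$, with exterior unit normal $N$ and normal velocity $\kappa$, we require
\begin{equation}\label{bc}
v\cdot N=\kappa,\qquad P=\tfrac12|H|^2,\qquad B\cdot N=H\cdot N=0.
\end{equation}
In words, the interface is material, the total pressure is continuous, and the plasma is a perfect conductor. The initial data are smooth:
\begin{equation}\label{data}
(\Omega_t,v,B)|_{t=0}=(\Omega_0,v_0,B_0),\quad \dv v_0=\dv B_0=0,\quad B_0\cdot N|_{\Gamma_0}=0.
\end{equation}

Two stability conditions have governed the study of this problem. They are the Taylor sign condition
\begin{equation}\label{taylor}
a:=-\nb_N\big(P-\tfrac12|H|^2\big)>0\quad\text{on }\Gamma_t
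\end{equation}
and the non-collinearity condition
\begin{equation}\label{noncol}
B\times H\ne0\quad\text{on }\Gamma_t.
\end{equation}
Both are visible in the model dispersion relation $\tau^2=(k\cdot B)^2+(k\cdot H)^2+a|k|$ for short surface waves. If $B\times H=0$ and $a<0$, it has growth rates of order $|k|^{1/2}$.

For the Euler equations, the role of \eqref{taylor} was established in \cite{Ebin,CL,Lin}, among other works. Hao and Luo \cite{HL14} identified its counterpart for the total pressure in MHD, and proved a priori estimates when $|B|$ and $P$ are constant on the boundary. For $H=0$, well-posedness under \eqref{taylor} was then proved by Gu and Wang \cite{GW}, and at low regularity by Ifrim, Pineau, Tataru and Taylor \cite{IPTT} and Hao and Yang \cite{HY}. An example of ill-posedness with the wrong sign is given in \cite{HL20}.

For $H\neq0$, condition \eqref{noncol} was introduced by Trakhinin \cite{Tr10}. It gives nonlinear well-posedness for compressible plasmas \cite{ST} and, by Sun, Wang and Zhang \cite{SWZ} and Liu and Xin \cite{LX}, for incompressible ones. See \cite{LL} for the planar analogue and \cite{Hao17,Tr16} for estimates under \eqref{taylor}. Trakhinin \cite{Tr16} showed that the frozen coefficient problem is ill-posed exactly when both conditions are violated. He proposed, as the most general hypothesis, that one of the two should hold at each point. We know of no earlier well-posedness theorem for smooth data in three dimensions, without surface tension or dissipation, that goes outside this hypothesis.

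We show that neither condition is needed. Consider the tangent vector fields
\[
Z=D_tH-H\cdot\nb v,\qquad [B,H]=B\cdot\nb H-H\cdot\nb B\qquad\text{on }\Gamma_t.
\]
The field $Z$ measures the failure of $H$ to be frozen into the interface. Its initial value is determined by $\Omega_0$, $v_0$, $H_*(0)$ and $\D_tH_*(0)$. Liu and Xin \cite{LX} singled it out as the source of a term that the standard energy cannot control. Here it is the stabilizing term. Our hypothesis is
\begin{equation}\label{rot}
|k\cdot Z|>|k\cdot[B,H]|\quad\text{for all } k\in T\Gamma_t\setminus0\text{ with }k\cdot B=k\cdot H=0.
\end{equation}
It is vacuous where \eqref{noncol} holds. If $B$ is a smooth multiple of $H$ on $\Gamma_t$, in particular if $B=0$, it reduces to $H\times Z\ne0$. We prove the following three results.

\begin{theorem}\label{thm.main}
Suppose that the data \eqref{data} and $H_*$ satisfy \eqref{rot} at $t=0$. Then there is $T>0$ such that \eqref{mhd}--\eqref{data} has a unique smooth solution on $[0,T]$. The same $T$ serves for all data in a $C^\infty$ neighborhood, and the flow map and the pressure depend smoothly on the data.
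\end{theorem}

No assumption is made on the sign or the size of $a$. Moreover, \eqref{rot} can be enforced from outside, by the wall current alone.

\begin{theorem}\label{thm.torus}
Let $\overline{\Omega_0^v}$ be diffeomorphic to $\mathbb T^2\times[0,1]$. There are curl-free fields $H_*^1,H_*^2$ with the following property. For all $v_0,B_0$ as in \eqref{data}, Theorem \ref{thm.main} applies with $H_*=\cos(\omega t)H_*^1+\sin(\omega t)H_*^2$ as soon as $|\omega|\ge\omega_0(v_0,B_0)$.
\end{theorem}

The basic example is the field-free pinch. Use cylindrical coordinates $(\varrho,\vartheta,z)$, with $z$ $2\pi$-periodic, and let $\dom=\{\varrho<2\}$. For any smooth $I(t)$ and $h(t)$,
\begin{equation}\label{pinch}
\Omega_t=\{\varrho<1\},\quad v=B=0,\quad H=H_*=\frac{I}{\varrho}e_\vartheta+he_z,\quad P=\frac{I^2+h^2}2
\end{equation}
is a solution. It has $B\times H=0$ and $a=-I^2$ on the whole interface.

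\begin{theorem}\label{thm.pinch}
Let $I(0)\ne0$. The conclusion of Theorem \ref{thm.main} holds for the data of \eqref{pinch} if and only if $Ih'-hI'\ne0$ at $t=0$.
\end{theorem}

When the pitch changes in this way, all nearby data with $B_0=0$, with no symmetry, produce smooth solutions that violate both \eqref{taylor} and \eqref{noncol} everywhere for a positive time. The results have two limitations. Our estimates lose a fixed number of derivatives, so the statements are in $C^\infty$. Also, apart from Theorem \ref{thm.pinch}, we make no claim when \eqref{rot} fails.

The mechanism is easy to describe for $B=0$. A wave covector $k$ carried by the flow satisfies $D_t(k\cdot H)=k\cdot Z$. It therefore stays in the unstable zone $|k\cdot H|\lesssim|k|^{1/2}$ only for a time $O(|k|^{-1/2})$, which compensates for the growth rate. Stabilization by time-dependent fields is an old idea in plasma physics, studied for linear modes of symmetric configurations \cite{BGR,Wei,SVMR}. Mathematically, \eqref{rot} is the effective hyperbolicity of the interface equation. For scalar differential operators this theory is due to Ivrii and Petkov, Iwasaki, Melrose and Nishitani \cite{IP,Iwa,Mel,Nis}, and our weight is modeled on the weights used by Nishitani.

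That theory does not apply directly, because the interface is coupled to Alfv\'en waves in the interior. An estimate that loses derivatives cannot be iterated through this coupling. We deal with this by measuring an interior field through all the boundary functions that it can produce, each in the weighted boundary norm. Condition \eqref{rot} says that the weight decreases along both families of Alfv\'en waves, so the coupled system closes in this norm. The loss is then independent of the order of differentiation, and the Nash--Moser theorem applies, as it did in \cite{Lin,ST}.

In Section \ref{s.lag} we pass to a fixed domain and construct a time function. Section \ref{s.lin} splits the linearized problem into an interior and a boundary equation. The basic weighted estimates are proved in Section \ref{s.basic}, and the estimates of arbitrary order in Section \ref{s.high}. Section \ref{s.nl} proves Theorem \ref{thm.main}, and Section \ref{s.ex} proves Theorems \ref{thm.torus} and \ref{thm.pinch}. The appendix contains the quoted theorems and two commutator lemmas.

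\section{The Problem in Lagrangian Coordinates}\label{s.lag}

Write $\Omega,\Omega^v,\Gamma$ for the initial regions and interface, and $x(t,y)$, $y\in\Omega$, for the flow map. Nearby initial domains are described by allowing $x(0)\neq\mathrm{id}$. The induction equation says that $B\circ x=Xx$, where $X$ is a vector field on $\overline\Omega$, independent of $t$ and tangent to $\Gamma$. Set
\[
\Box=\D_t^2-X^2,\qquad J=\det(\D x/\D y).
\]
From now on $\nb$, $\dv$ and $\Delta$ are the Eulerian operators written in the coordinates $y$. Since $\dv v_0=0$, the problem is equivalent to
\begin{equation}\label{lag}
\Box x+\nb P=0,\quad \D_t^2\log J=0\quad\text{in }\Omega,\qquad P=\tfrac12|H|^2\quad\text{on }\Gamma.
\end{equation}

We extend $x-y$ to $\dom$ by a fixed linear extension operator, so that it vanishes near the wall. If $x-y$ is small in $C^1$, the extended $x$ is a diffeomorphism. The pull-back of the one-form $H\cdot dx$ is then $\alpha+d\phi$, where $\alpha=H_*\cdot dy$ and $\phi=0$ on $\D\dom$. The conditions $\dv H=0$ and $H\cdot N=0$ form a uniquely solvable elliptic problem for $\phi$. So $H$ is determined at each time by $x$ and $\alpha$. Let $Y(t)$ be the vector field on $\Gamma$ with $H\circ x=Yx$. Then $x$ carries $\D_tY$ to $Z$ and $[X,Y]$ to $[B,H]$.

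A \emph{background} is a smooth quadruple $c=(x,p,X,\alpha)$ on $[0,T]$, with $p|_\Gamma=0$, $X$ time independent and tangent to $\Gamma$, and $\alpha$ closed. It need not be a solution. Fix a linear extension operator $\mathsf e$ from $\Gamma$ to $\overline\Omega$, put $P=p+\mathsf e(\frac12|H|^2)$, and define
\begin{equation}
\Phi(c)=\big(\Box x+\nb P,\ \D_t^2\log J,\ x(0),\ \D_tx(0),\ X,\ \alpha\big).
\end{equation}
The last four entries are the data; neighborhoods and smooth dependence in Theorem \ref{thm.main} refer to them. The source and target spaces are tame Fr\'echet spaces. The map $\Phi$ is smooth and tame, being composed of differential operators and solution operators of elliptic problems \cite[Part II]{Ham}.

\begin{lemma}\label{lem.formal}
The data determine the Taylor series at $t=0$ of any smooth solution. For small $T$ there is a background $c^0$ with the given data such that the first two components of $\Phi(c^0)$ vanish to infinite order at $t=0$.
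\end{lemma}

\begin{proof}
We have $\D_t^2\log J=\dv\D_t^2x-\tr(\nb\D_tx)^2$. Hence \eqref{lag} is equivalent to $\D_t^2x=X^2x-\nb P$, where
\[
\Delta P=\dv X^2x-\tr(\nb\D_tx)^2,\qquad P|_\Gamma=\tfrac12|H|^2.
\]
This expresses $\D_t^2x$ as a smooth function of $(t,x(t),\D_tx(t))$, so it determines all $\D_t^jx(0)$ recursively. Choose $x^0$ with this Taylor series by Borel's lemma, and define its pressure by the same Dirichlet problem.
\end{proof}

We use the following conventions. The letter $\U$ denotes a $C^\infty$ neighborhood of $c^0$, which will be shrunk finitely many times. Constants in $\lesssim$ are uniform for $c\in\U$ and $t\in[0,T]$. We write $\norm\cdot_m$ for $C^m$ norms in space and time, and add $1$ to the norm in the case of $c$. The letter $r$ denotes integers that do not depend on the order $m$ of differentiation. On $\Gamma$ we use the initial metric and measure, and put $\Lambda=(1-\Delta_\Gamma)^{1/2}$. The class of pseudodifferential operators of order $\mu$ and type $(1,0)$ on $\Gamma$ is $\Psi^\mu$.

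For $k\in T^*\Gamma$ put $\sx=\jb{k,X}$ and $\sy=\jb{k,Y}$. Then \eqref{rot} reads
\begin{equation}\label{rot2}
|\D_t\sy|>|\{\sx,\sy\}|\quad\text{where }\sx=\sy=0,\ k\ne0.
\end{equation}
By compactness this is an open condition. We may assume that it holds on $[0,T]$ for all $c\in\U$.

\begin{lemma}\label{lem.time}
For small $T$ and $\U$ there are $\delta>0$ and symmetric operators $\Theta(t)\in\Psi^{1/2}$, depending smoothly on $t$ and $c$, whose principal symbol $\theta$ satisfies
\begin{equation}\label{time1}
\D_t\theta-|\{\sx,\theta\}|-|\{\sy,\theta\}|\ge2\delta|k|^{1/2}\quad\text{on }T^*\Gamma\setminus0,
\end{equation}
and such that
\begin{equation}\label{time2}
\Theta\Lambda^{1/2}\in\Psi^0X+\Psi^0Y+\Psi^0.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z_0=\D_tY(0)$ for the background $c^0$, and $\sz=\jb{k,Z_0}$. Let $\Theta$ be the symmetric part of $-\Lambda^{-3/2}\big(Z_0Y+C_0t(X^2+Y^2)\big)$. Then
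\[
\theta=|k|^{-3/2}\big(\sz\sy+C_0t(\sx^2+\sy^2)\big),
\]
which gives \eqref{time2}. For $t=0$, $c=c^0$ and $|k|=1$, the left side of \eqref{time1} is at least
\[
\sz^2-|\sz\{\sx,\sy\}|-C|\sy|+C_0(\sx^2+\sy^2),
\]
with $C$ independent of $C_0$. By \eqref{rot2}, the sum of the first three terms is positive on the compact set where $\sx=\sy=0$. The whole expression is therefore positive everywhere if $C_0$ is large. Fix such a $C_0$, and use continuity in $(t,c)$ and homogeneity.
\end{proof}

\section{The Linearized Equations and Their Splitting}\label{s.lin}

Let $\DN$ and $\DN_v$ be the nonnegative Dirichlet-to-Neumann operators of the plasma and of the vacuum region, pulled back to $\Gamma$. The second is taken with zero Dirichlet data on the wall, and is invertible. Let $(\xi,\dot p)$ be a variation of $(x,p)$, with $X$ and $\alpha$ fixed, and let $\dot P$ be the variation of $P$. As usual for displacement equations \cite{FR}, we use the Eulerian variation $q=\dot P-\xi\cdot\nb P$. Write $\xi_N=\xi\cdot N$.

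\begin{lemma}\label{lem.lin}
The variations of the first two components of $\Phi$ are $\Box\xi+(\nb^2P)\xi+\nb q$ and $\D_t^2\dv\xi$. The condition $\dot p|_\Gamma=0$ is equivalent to
\begin{equation}\label{linbc}
q|_\Gamma=\mathsf B\xi_N:=a\xi_N-Y\DN_v^{-1}\dv_{\Gamma_t}(\xi_NH).
\end{equation}
\end{lemma}

\begin{proof}
The variation of $\nb P$ is $\nb\dot P-(\nb\xi)^{\mathsf T}\nb P=\nb q+(\nb^2P)\xi$, and that of $\log J$ is $\dv\xi$. The Eulerian variation of $H$ is $\nb\psi$, where $\psi=\dot\phi-\xi\cdot H$ is harmonic and vanishes on the wall. Varying $H\cdot N=0$ and using $\dv H=0$, we get
\[
\nb_N\psi=H\cdot\nb\xi_N-\xi_NN\cdot\nb_NH=\dv_{\Gamma_t}(\xi_NH).
\]
Since $N$ points into the vacuum, $\psi|_\Gamma=-\DN_v^{-1}\dv_{\Gamma_t}(\xi_NH)$. The condition $\dot p|_\Gamma=0$ means that $q=H\cdot\nb\psi+\xi\cdot\nb(\frac12|H|^2-P)$ on $\Gamma$. The last term is $a\xi_N$, because $P=\frac12|H|^2$ on $\Gamma$ for every background.
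\end{proof}

To invert $D\Phi(c)$ we make some reductions. The variations of $X$ and $\alpha$ are prescribed, so their contributions go to the right side. We subtract $\xi(0)+t\D_t\xi(0)$ from $\xi$. Then $\dv\xi$ is a known function that vanishes to second order at $t=0$. We remove it by subtracting the gradient of the solution of a Dirichlet problem. This adds a known term to \eqref{linbc}, whose extension by $\mathsf e$ we subtract from $q$. Each step is tame and uses no information from later times. We are left with
\begin{equation}\label{lin}
\begin{gathered}
\Box\xi+A\xi+\nb q=F,\quad \dv\xi=0\quad\text{in }\Omega,\\
q=\mathsf B\xi_N\quad\text{on }\Gamma,\qquad \xi=\D_t\xi=0\quad\text{at }t=0,
\end{gathered}
\end{equation}
where $A=\nb^2P$.

Let $\Pi$ and $\Pi_0$ be the orthogonal projections in $L^2(\Omega,Jdy)$ onto $\nb H^1(\Omega)$ and $\nb H_0^1(\Omega)$, and let $\PP=1-\Pi$. Let $\mathcal H$ be the harmonic extension from $\Gamma$ to $\Omega$, let $J_\Gamma$ be the area Jacobian of $x|_\Gamma$, and let $\pi$ be the projection of $L^2(\Gamma)$ onto the constants. Define operators between $L^2(\Gamma)$ and $L^2(\Omega)$ by
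\[
\cT=\nb\mathcal H\Lambda^{-1/2},\qquad \gamma=\cT^*J,\qquad E=\cT(\gamma\cT+\pi)^{-1},
\]
where the adjoint refers to the fixed measures. Green's formula gives
\[
\gamma\nb q=\Lambda^{-1/2}J_\Gamma\DN(q|_\Gamma),\quad \gamma\PP=0,\quad\PP E=0,\quad\gamma E=1-\pi,\quad\pi\gamma=0.
\]
If $\dv\xi=0$, then $\gamma\xi=\Lambda^{-1/2}(J_\Gamma\xi_N)$ and
\begin{equation}\label{split}
\xi=\eta+Eu,\qquad \eta=\PP\xi,\quad u=\gamma\xi.
\end{equation}

The operators $\DN$ and $\DN_v$ are classical elliptic operators of order one with the same principal symbol, the length of $k$ in the metric of $\Gamma_t$ \cite[Chapter 7]{Tay}. Hence
\begin{equation}\label{Q}
Q:=\Lambda^{-1/2}J_\Gamma\DN\mathsf BJ_\Gamma^{-1}\Lambda^{1/2}=-Y^2+R,\qquad R\in\Psi^1.
\end{equation}
The parametrix construction is uniform on bounded sets of smooth metrics. So any finite number of seminorms of $R$ is bounded on a small enough $\U$. The coefficient $a$ enters only through $R$.

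\begin{lemma}\label{lem.split}
Under \eqref{split}, smooth solutions of \eqref{lin} correspond exactly to smooth solutions, with zero Cauchy data, of
\begin{subequations}\label{sys}
\begin{align}
\Box\eta&=[\Box,\PP]\eta+\PP\big(F-A\xi-[\Box,E]u\big),\label{sys1}\\
\Box u+Qu&=[\Box,\gamma]\xi+\gamma(F-A\xi),\label{sys2}
\end{align}
\end{subequations}
where $\xi$ stands for $\eta+Eu$ and no constraint is imposed on $(\eta,u)$.
\end{lemma}

\begin{proof}
Applying $\PP$ and $\gamma$ to \eqref{lin} gives \eqref{sys}. For the converse, note that for any operator $K$,
\begin{equation}\label{boxcomm}
[\Box,K]=2[\D_t,K]\D_t-2[X,K]X+[\D_t,[\D_t,K]]-[X,[X,K]].
\end{equation}
For $K=\PP,E,\gamma$, these commutators are bounded on $L^2$ by Lemma \ref{lem.ops}. Since $\PP[\Box,\PP]\PP=0$, equation \eqref{sys1} yields
\[
\Box(\Pi\eta)=\Pi\Box\eta-[\Box,\PP]\eta=-\PP[\Box,\PP]\Pi\eta.
\]
As $X$ is tangent to $\Gamma$, the $L^2$ energy estimate gives $\Pi\eta=0$. Hence $\dv\xi=0$ and $\gamma\xi=u-\pi u$. Now \eqref{sys1} gives $\PP(\Box\xi+A\xi-F)=0$, so $\Box\xi+A\xi-F=-\nb q$ for some smooth $q$. Equation \eqref{sys2} becomes $\D_t^2\pi u+Qu=\gamma\nb q$. Applying $\pi$ gives $\pi u=0$. Therefore $\DN(q|_\Gamma-\mathsf B\xi_N)=0$, and \eqref{lin} holds after adding a function of $t$ to $q$.
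\end{proof}

Put $w=(\eta,u)$. By \eqref{Q} and \eqref{boxcomm}, the system \eqref{sys} has the form
\begin{equation}\label{abs}
\cP w:=\big(\Box\eta,\ \Box u-Y^2u+Ru\big)=K_0w+K_1\D_tw+K_2Xw+f,
\end{equation}
with $f=(\PP F,\gamma F)$. The entries of the $K_i$ are sums of products of $A$, $\PP$, $E$, $\gamma$ and their commutators with $\D_t$ and $X$.

\section{The Basic Weighted Energy Estimates}\label{s.basic}

Let $\jb s=(1+s^2)^{1/2}$. For a positive integer $n$, to be chosen below, set
\[
G(s)=(s+\jb s)^{-2n},\qquad |u|_t=\norm{G(\Theta(t))u}_{L^2(\Gamma)}.
\]
Then $G'/G=-2n\jb s^{-1}$. Both $G$ and $1/G$ are symbols of order $2n$, and $G^{(j)}/G$ is a symbol of order $-j$. Lemma \ref{lem.fc} therefore gives
\begin{equation}\label{loss}
\norm u_{H^{-n}(\Gamma)}\lesssim|u|_t\lesssim\norm u_{H^n(\Gamma)}.
\end{equation}
It also shows that, for $K\in\Psi^\mu$ and any symbol $g$ of order $0$,
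\begin{equation}\label{conj}
G(\Theta)KG(\Theta)^{-1}-K\quad\text{and}\quad[g(\Theta),K]\quad\text{have order }\mu-\tfrac12.
\end{equation}
For the first operator, use the expansion \eqref{expand} with $\ell=2n+2$ and compose it with $G(\Theta)^{-1}$, which has order $n$. In particular, operators in $\Psi^0$ are bounded for $|\cdot|_t$, with norm controlled by finitely many seminorms.

\begin{theorem}\label{thm.bdry}
There are $n$ and $\U$ such that the following holds for $c\in\U$. For every smooth $f$, the equation $\Box u-Y^2u+Ru=f$ on $[0,T]\times\Gamma$ has a unique smooth solution with zero Cauchy data. The vector $U=(\D_tu,Xu,Yu,\Lambda^{1/2}u)$ satisfies
\begin{equation}\label{bdry}
|U(t)|_t\lesssim\int_0^t|f(s)|_s\,ds.
\end{equation}
Moreover, if $e^{\sigma X}$ denotes composition with the flow of $X$, then for $z\in C^\infty(\Gamma)$,
\begin{equation}\label{flow}
|e^{\sigma X}z|_t\lesssim|z|_s\qquad\text{whenever }|\sigma|\le t-s.
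\end{equation}
\end{theorem}

\begin{proof}
The components $U_0,\dots,U_3$ of $U$ satisfy
\begin{align*}
\D_tU_0&=XU_1+YU_2-R\Lambda^{-1/2}U_3+f,&\D_tU_1&=XU_0,\\
\D_tU_2&=YU_0+(\D_tY)\Lambda^{-1/2}U_3,&\D_tU_3&=\Lambda^{1/2}U_0.
\end{align*}
Write this as $\cL U=\mathcal SU+(f,0,0,0)$, where $\cL=\D_t-\sigma_1X-\sigma_2Y$ and $\sigma_1,\sigma_2$ are constant symmetric matrices of norm one. The matrix $\mathcal S$ has entries in $\Psi^{1/2}$, and its nonzero entries lie in the row or the column of $U_3$. By \eqref{time1}, the operator $b=[\cL,\Theta]\in\Psi^{1/2}$ has a symmetric principal symbol that is at least $2\delta|k|^{1/2}$.

Put $W=G(\Theta)U$ and $\widehat W=\jb\Theta^{-1/2}W$. In this proof $\norm\cdot$ and $(\cdot,\cdot)$ refer to $L^2(\Gamma)$, and constants depend on $n$ only where indicated. By Lemma \ref{lem.fc}, the operator $G(\Theta)\cL G(\Theta)^{-1}$ equals $\cL+2n\,b\jb\Theta^{-1}$ up to an operator of order $0$. Together with \eqref{conj}, this gives
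\begin{equation}\label{Weq}
\cL W+2n\,b\jb\Theta^{-1}W=\mathcal SW+(G(\Theta)f,0,0,0)+O_n(\norm W),
\end{equation}
with the error measured in $L^2$. By \eqref{conj} and G\aa rding's inequality,
\begin{equation}\label{good}
\operatorname{Re}(b\jb\Theta^{-1}W,W)\ge\operatorname{Re}(b\widehat W,\widehat W)-C\norm W^2\ge\delta\norm{\widehat W}_{H^{1/4}}^2-C\norm W^2.
\end{equation}

We next estimate $(\mathcal SW,W)$. By \eqref{time2}, $\Theta U_3=KU$ for a row vector $K$ with entries in $\Psi^0$. By \eqref{conj}, $\Theta W_3$ differs from $KW$ by an operator of order $-\frac12$ applied to $W$. Insert this in the identity $W_3=\jb\Theta^{-2}W_3+\Theta\jb\Theta^{-2}(\Theta W_3)$, and commute one factor $\jb\Theta^{-1/2}$ through $K$. We obtain
\[
W_3=\jb\Theta^{-1/2}M\widehat W+M_nW,\qquad M\widehat W=\jb\Theta^{-1}\widehat W_3+\Theta\jb\Theta^{-1}K\widehat W.
\]
Here $M$ has order $0$ and does not depend on $n$, while $M_n$ has order $-\frac12$. For $L\in\Psi^{1/2}$ and any $i$, it follows that
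\[
(LW_3,W_i)=(LM\widehat W,\widehat W_i)+O_n(\norm W^2).
\]
Every term of $(\mathcal SW,W)$ has this form, up to complex conjugation. Hence
\begin{equation}\label{bad}
|(\mathcal SW,W)|\le C_1\norm{\widehat W}_{H^{1/4}}^2+C_n\norm W^2,
\end{equation}
where $C_1$ is independent of $n$ and uniform on $\U$.

Fix $n$ with $2n\delta\ge C_1$, and then shrink $\U$ so that the constants $C_n$ are uniform. The operator $\sigma_1X+\sigma_2Y$ is skew-adjoint up to a bounded operator. So \eqref{Weq}--\eqref{bad} give
\[
\frac d{dt}\norm W^2\lesssim\norm W^2+\norm W\,|f|_t.
\]
This proves \eqref{bdry} and uniqueness.

For a constant $|\beta|\le1$, the commutator of $\D_t-\beta X$ with $\Theta$ is also positive, by \eqref{time1}. The same computation, with $\mathcal S=0$, applies to $e^{\beta(t-s)X}z$ and proves \eqref{flow}.

It remains to prove existence for a fixed $c$. Conjugation by $\Lambda^\mu$ changes the operator $\Box-Y^2+R$ by an element of $\Psi^0X+\Psi^0Y+\Psi^0$, which Gronwall's inequality absorbs. So \eqref{bdry} holds for $(\Lambda^\mu u,\Lambda^\mu f)$, for all real $\mu$ and with the same $n$. By \eqref{loss}, this is an estimate in every Sobolev space with a fixed loss. The adjoint operator has the same form. It obeys the same estimates backward in time, since \eqref{time1} and \eqref{time2} are preserved when $t$ is reversed and $\Theta$ is replaced by $-\Theta$. The Hahn--Banach theorem now gives, for each $\mu$, a weak solution of the Cauchy problem in $L^2(0,T;H^\mu)$. The equation gives its regularity in time. By the forward estimate it is independent of $\mu$ for large $\mu$, so it is smooth.
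\end{proof}

We now carry the weight into the interior. Call a vector field on $\overline\Omega$ \emph{tangential} if it is smooth and tangent to $\Gamma$. Such a field $V$ acts on functions on $\Omega$ and on $\Gamma$. Hence $\ad_VK=[V,K]$ makes sense for operators $K$ from either of $L^2(\Omega)$, $L^2(\Gamma)$ to either. Let $\cB$ be the class of $K$ for which all the norms
\[
\norm K_{[j]}=\sum_{i=0}^j\sup\big\{\norm{\ad_{V_1}\cdots\ad_{V_i}K}_{L^2\to L^2}:\ \norm{V_1}_{C^{d_i}},\dots,\norm{V_i}_{C^{d_i}}\le1\big\}
\]
are finite. The $V$'s are tangential, and $d_i$ is a fixed, sufficiently large increasing sequence (see Lemma \ref{lem.ops}). By the Leibniz rule,
\begin{equation}\label{alg}
\norm{KK'}_{[j]}\le C_j\norm K_{[j]}\norm{K'}_{[j]}.
\end{equation}

By Theorem \ref{thm.CM} and the closed graph theorem, the operators in $\cB$ from $\Gamma$ to $\Gamma$ embed continuously in $\Psi^0$. Hence there is $j_0\ge n$ such that $|Ku|_t\lesssim\norm K_{[j_0]}|u|_t$ for these operators. Fix finitely many tangential fields $S_i$ that generate all tangential fields over $C^\infty(\overline\Omega)$, and write $S^I$ for their products. For a field $z$ on $\Omega$ with all $S^Iz\in L^2$, define
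\begin{equation}\label{intnorm}
|z|_t=\sup\big\{|Kz|_t:\ K\in\cB\text{ maps }L^2(\Omega)\text{ to }L^2(\Gamma),\ \norm K_{[j_0]}\le1\big\}.
\end{equation}

\begin{lemma}\label{lem.norm}
For $z$ on $\Omega$ or on $\Gamma$, and $K\in\cB$,
\begin{equation}\label{normprop}
|Kz|_t\lesssim\norm K_{[j_0]}|z|_t,\qquad|z|_t\lesssim\sum_{|I|\le n}\norm{S^Iz}_{L^2}.
\end{equation}
Estimate \eqref{flow} also holds on $\Omega$.
\end{lemma}

\begin{proof}
For $K$ with values on $\Gamma$, the first bound follows from the choice of $j_0$ or from \eqref{intnorm}. For $K$ with values on $\Omega$, compose with a test operator from \eqref{intnorm} and use \eqref{alg}. The second bound follows from \eqref{loss} by commuting $S^I$ through the test operator.

For \eqref{flow}, write $Ke^{\sigma X}=e^{\sigma X}K_\sigma$, where $K_\sigma=e^{-\sigma X}Ke^{\sigma X}$. The flow of $X$ maps tangential fields to tangential fields, boundedly in each $C^{d_i}$. So $\norm{K_\sigma}_{[j_0]}\lesssim\norm K_{[j_0]}$. By \eqref{flow} on $\Gamma$, we get $|Ke^{\sigma X}z|_t\lesssim|K_\sigma z|_s\lesssim|z|_s$.
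\end{proof}

For $w=(\eta,u)$, set
\[
\mathbf U[w]=(\eta,\D_t\eta,X\eta,\D_tu,Xu,Yu,\Lambda^{1/2}u).
\]

\begin{theorem}\label{thm.basic}
Every smooth $w$ with zero Cauchy data satisfies
\begin{equation}\label{basic}
|\mathbf U[w](t)|_t\lesssim\int_0^t|\cP w(s)|_s\,ds.
\end{equation}
The operator $\cP$ maps such $w$ onto all smooth right sides.
\end{theorem}

\begin{proof}
The boundary component is covered by Theorem \ref{thm.bdry}. In the interior,
\[
(\D_t\pm X)\eta(t)=\int_0^te^{\pm(t-s)X}\Box\eta(s)\,ds,\qquad\eta(t)=\int_0^t\D_t\eta(s)\,ds,
\]
and we apply \eqref{flow} with $\sigma=\pm(t-s)$ and $\sigma=0$. Solving two transport equations in succession inverts $\Box=(\D_t-X)(\D_t+X)$.
\end{proof}

\section{The Energy Estimates of Arbitrary Order}\label{s.high}

\begin{theorem}\label{thm.tame}
There are $\U$ and $r$ such that, for $c\in\U$, the equation $D\Phi(c)\dot c=g$ has a unique smooth solution for every smooth $g$, and
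\begin{equation}\label{tame}
\norm{\dot c}_m\le C_m\big(\norm g_{m+r}+\norm c_{m+r}\norm g_r\big),\qquad m\ge0.
\end{equation}
The estimate $\norm{\dot c}_0\le C\norm g_r$ also holds on each $[0,t]\subset[0,T]$, with $C$ independent of $t$.
\end{theorem}

\begin{proof}
By Section \ref{s.lin}, it suffices to treat \eqref{abs} with zero Cauchy data. Implicit constants may now depend on $m$. For a smooth solution and $m\ge n+1$, put
\begin{align*}
e_l(t)&=\norm{(\eta,\D_t\eta,X\eta)}_{H^l(\Omega)}+\norm{\D_tu}_{H^l(\Gamma)}+\norm u_{H^{l+1}(\Gamma)},\\
\mathcal E_m(t)&=\sum_{|I|\le m}|\mathbf U[S^Iw]|_t+e_{m-n-1}(t).
\end{align*}
We claim that
\begin{equation}\label{Em}
\mathcal E_m(t)\lesssim\int_0^t\big(\mathcal E_m+\norm c_{m+r}e_0+\norm f_{H^{m+n}}\big)\,ds.
\end{equation}

Let $\ad^I$ denote the iterated commutator with the factors of $S^I$. By \eqref{abs} and the Leibniz rule, $\cP S^Iw-S^If$ is a sum of terms
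\begin{equation}\label{terms}
\pm\ad^{I'}(L)\,S^{I''}w,\qquad|I'|+|I''|=|I|\le m.
\end{equation}
Here either $L\in\{K_0,K_1\D_t,K_2X\}$, or $L\in\{X^2,Y^2,R\}$ and $|I'|\ge1$.

Suppose first that $|I'|\le2n+2$. We show that \eqref{terms} is a sum of operators in $\cB$, with bounded norms $\norm\cdot_{[j_0]}$, applied to components of $\mathbf U[S^{\tilde I}w]$ with $|\tilde I|\le m$.
\begin{itemize}
\item For $K_0$, $K_1\D_t$ and $K_2X$, this follows from Lemma \ref{lem.ops}(i), since commutators of $X$ with the $S_i$ are smooth combinations of the $S_i$.
\item For $R$, we have $|I''|\le m-1$ and $\ad^{I'}R\in\Psi^1=\Psi^0+\sum_i\Psi^0S_i$.
\item For $X^2$ with $|I'|=1$, write $[S,X]=\sum_i\beta_iS_i$. Then $[S,X^2]=\sum_i(2\beta_iXS_i+\beta_i'S_i)$ with smooth $\beta_i'$, and $|I''|\le m-1$. The operator $Y^2$ is treated in the same way.
\item For $X^2$ or $Y^2$ with $|I'|\ge2$, the commutator is a polynomial of degree two in the $S_i$, and $|I''|\le m-2$.
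\end{itemize}
Only a fixed number of derivatives of $c$ is involved. By Lemma \ref{lem.norm}, the norms $|\cdot|_t$ of these terms are $\lesssim\mathcal E_m$. None of them has to be added to $R$, which is why $n$ does not grow with $m$.

Suppose next that $i=|I'|\ge2n+3$. By the second bound in \eqref{normprop}, the Leibniz rule and Lemma \ref{lem.ops}(ii), the norm $|\cdot|_t$ of \eqref{terms} is at most $C\norm c_{i+r_1}e_{m-i+n+2}$, with $r_1$ independent of $m$. Interpolation in both scales of norms gives
\[
\norm c_{i+r_1}e_{m-i+n+2}\lesssim\norm c_{2n+3+r_1}e_{m-n-1}+\norm c_{m+n+2+r_1}e_0.
\]
We shrink $\U$ so that $\norm c_{2n+3+r_1}$ is bounded. Theorem \ref{thm.basic} now bounds the weighted part of $\mathcal E_m$ by the right side of \eqref{Em}.

By \eqref{loss}, the weighted part controls $\norm{(u,\D_tu)}_{H^{m-n}(\Gamma)}$, and hence the boundary part of $e_{m-n-1}$. For the interior part, put $l=m-n-1$ and use the ordinary $H^l(\Omega)$ estimate for the transport operators $\D_t\pm X$. There is no boundary term. The commutators with derivatives of order at most $l$, applied to $z$, are bounded by $C(\norm z_{H^l}+\norm c_{l+r}\norm z_{L^2})$. By Lemma \ref{lem.ops}(iii),
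\[
\norm{\Box\eta}_{H^l}\lesssim e_l+\norm c_{l+r}e_0+\norm f_{H^l}.
\]
This proves \eqref{Em}.

For $m=n+1$ the factor $\norm c_{m+r}$ is bounded on a small $\U$, so Gronwall's inequality gives $e_0(t)\lesssim\int_0^t\norm f_{H^{2n+1}}ds$. For general $m$ it then gives
\begin{equation}\label{space}
e_{m-n-1}(t)\lesssim\int_0^t\big(\norm f_{H^{m+n}}+\norm c_{m+r}\norm f_{H^{2n+1}}\big)\,ds.
\end{equation}
In particular, the solution is unique.

For existence, fix $c$, put $w^0=0$, and use Theorem \ref{thm.basic} to solve
\[
\cP w^{j+1}=K_0w^j+K_1\D_tw^j+K_2Xw^j+f
\]
with zero Cauchy data. The proof of \eqref{Em} and Gronwall's inequality give
\[
\mathcal E_m[w^{j+1}-w^j](t)\le C(m,c)\int_0^t\mathcal E_m[w^j-w^{j-1}]\,ds.
\]
So the iterates converge on $[0,T]$ for every $m$.

Finally, \eqref{abs} expresses $\D_t^2w$ through two space derivatives of $w$ and through $\D_tw$. Differentiating it repeatedly, and using Lemma \ref{lem.ops}(iii) and interpolation, we see that each time derivative costs at most one space derivative, with a tame bound. We recover $\xi$ from \eqref{split} and $q$ from \eqref{lin}. Then \eqref{space} and Sobolev embedding give \eqref{tame}. Every bound at time $t$ involves the right side only on $[0,t]$, which proves the last assertion.
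\end{proof}

\section{Existence and Uniqueness for the Nonlinear Problem}\label{s.nl}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Theorem \ref{thm.tame}, $D\Phi(c)$ has a tame inverse for $c\in\U$. The inverse is jointly continuous, by \eqref{tame} and the resolvent identity. By Theorem \ref{thm.NM}, $\Phi$ has a smooth inverse on a neighborhood of $\Phi(c^0)$.

Let $(f^0,g^0)$ be the first two components of $\Phi(c^0)$. Take a smooth $\chi$ with $\chi(s)=0$ for $s\le1$ and $\chi(s)=1$ for $s\ge2$. By Lemma \ref{lem.formal}, $\chi(t/\varepsilon)(f^0,g^0)\to(f^0,g^0)$ in $C^\infty$ as $\varepsilon\to0$. Fix a small $\varepsilon$. For all data $\mathsf d$ close to the given data,
\[
c=\Phi^{-1}\big(\chi(t/\varepsilon)f^0,\ \chi(t/\varepsilon)g^0,\ \mathsf d\big)
\]
is defined, depends smoothly on $\mathsf d$, and solves \eqref{lag} on $[0,\varepsilon]$. If $\mathsf d$ satisfies the constraints in \eqref{data}, then $\D_tJ(0)=0$, so $J$ is independent of $t$. Hence $v=\D_tx\circ x^{-1}$ and $B=(Xx)\circ x^{-1}$ are divergence-free and solve \eqref{mhd}--\eqref{data}. Condition \eqref{rot} holds on all of $[0,\varepsilon]$.

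Suppose that a second smooth solution agrees with this one up to a time $t_0<\varepsilon$. We show that they agree a little longer. Since \eqref{rot} holds at $t_0$, we may assume $t_0=0$. Apart from Lemma \ref{lem.formal}, Sections \ref{s.lag}--\ref{s.high} used only that $c^0$ has $x(0)=\mathrm{id}$ and satisfies \eqref{rot} at $t=0$. So we may take $c^0$ to be the first solution, on a short interval.

Write the second solution as $c^0+\dot c$. By Lemma \ref{lem.formal}, $\dot c$ extends smoothly by zero to $t<0$. Since $\Phi(c^0+\dot c)=\Phi(c^0)$, Taylor's formula and Theorem \ref{thm.tame} give, for some $r'$ and with norms over $[0,t]$,
\[
\norm{\dot c}_0\le C\norm{D\Phi(c^0)\dot c}_r\le C\norm{\dot c}_{r'}^2\le C\norm{\dot c}_0^{3/2}\norm{\dot c}_{4r'}^{1/2}\le C'\norm{\dot c}_0^{3/2}.
\]
The interpolation is performed on $[-1,t]$, so $C'$ is independent of $t$. The left side is continuous in $t$ and vanishes at $t=0$. Therefore it vanishes identically.
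\end{proof}

\section{Rotating Fields and the Pinch}\label{s.ex}

\begin{proof}[Proof of Theorem \ref{thm.torus}]
Let $\vartheta_1,\vartheta_2$ be the two angles on $\overline{\Omega^v}\cong\mathbb T^2\times[0,1]$, extended slightly across $\Gamma$. Take $H_*^j=\nb\vartheta_j+\nb f_j$, with smooth $f_j$ to be chosen. The corresponding vacuum field in $\Omega^v$ is $H^j=\nb\vartheta_j+\nb\psi_j$, where $\psi_j=f_j$ on the wall. The trace $\psi_j|_\Gamma$ is a fixed function plus $\mathsf Lf_j$. Here $\mathsf Lf$ is the trace on $\Gamma$ of the harmonic function with Dirichlet data $f$ on the wall and zero Neumann data on $\Gamma$.

The range of $\mathsf L$ is dense in $C^\infty(\Gamma)$. Indeed, suppose that a distribution $\mu$ annihilates it. By Green's formula, the harmonic function with Neumann data $\mu$ on $\Gamma$ and zero Dirichlet data on the wall also has zero Neumann data on the wall. It vanishes by unique continuation, so $\mu=0$.

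We can therefore make $\psi_j|_\Gamma$ as small in $C^1$ as we wish. Then $H^j|_\Gamma=\nb_\Gamma(\vartheta_j+\psi_j)$, $j=1,2$, are linearly independent at every point. So there is $\delta>0$ such that $|k\cdot H^2|\ge\delta|k|$ for all tangent $k$ with $k\cdot H^1=0$.

The field $H$ depends linearly on $H_*$. Hence at $t=0$ we have $H=H^1$ and $Z=\omega H^2+Z^1$, where $Z^1$ and $[B_0,H^1]$ do not depend on $\omega$. Thus \eqref{rot} holds once $\delta|\omega|>\max_\Gamma\big(|Z^1|+|[B_0,H^1]|\big)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.pinch}]
On $\Gamma$ we have $Z=I'e_\vartheta+h'e_z$. So \eqref{rot} is equivalent to $Ih'-hI'\ne0$, and sufficiency follows from Theorem \ref{thm.main}.

Now let $Ih'=hI'$ at $t=0$, and suppose that the conclusion of Theorem \ref{thm.main} holds on some $[0,T]$. Differentiate the solution with respect to the initial velocity, in a divergence-free direction $\dot v_0$. By Lemma \ref{lem.lin}, the derivative $\xi$ satisfies
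\[
\D_t^2\xi+\nb q=0,\quad\dv\xi=0,\quad q|_\Gamma=\mathsf B\xi_N,\quad\xi(0)=0,\quad\D_t\xi(0)=\dot v_0.
\]
Since the derivative is a continuous linear map, $\sup|\xi|\le C\norm{\dot v_0}_{C^r}$ for some $C$ and $r$. By linearity we may allow complex $\dot v_0$.

Let $\dot v_0$ be the harmonic gradient with normal trace $e^{i(m\vartheta+lz)}$, and put $\lambda=(m^2+l^2)^{1/2}$. Its $C^r$ norm grows at most polynomially in $\lambda$. The function $q$ is harmonic, so the corresponding Fourier coefficient $\zeta(t)$ of $\xi_N$ solves
\[
\zeta''=\nu\Big(I^2-\frac{(mI+lh)^2}{\nu_v}\Big)\zeta,\qquad\zeta(0)=0,\quad\zeta'(0)=1.
\]
Here $\nu$ and $\nu_v$ are the eigenvalues of $\DN$ and $\DN_v$, and both are $\lambda+O(1)$.

Let $l\to\infty$, with $m$ an integer nearest to $-lh(0)/I(0)$. At $t=0$, both $mI+lh$ and $mI'+lh'=(I'/I)(mI+lh)$ are bounded. Hence $|mI+lh|\le C(1+\lambda t^2)$. For a small fixed $\delta>0$ and large $\lambda$, the coefficient of $\zeta$ is therefore at least $\delta^2\lambda$ on $0\le t\le\delta\lambda^{-1/4}$. It follows that
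\[
\zeta(\delta\lambda^{-1/4})\ge\frac{\sinh(\delta^2\lambda^{1/4})}{\delta\lambda^{1/2}}.
\]
This grows faster than every power of $\lambda$, which is a contradiction.
\end{proof}

\appendix
\section{Quoted Results and Some Commutator Estimates}

\begin{theorem}[Nash--Moser; {\cite[II.3.1.1 and III.1.1.1]{Ham}}]\label{thm.NM}
Let $\Phi$ be a smooth tame map from an open subset $\U$ of a tame Fr\'echet space into a tame Fr\'echet space. Suppose that $D\Phi(c)$ is bijective for all $c\in\U$, and that $(c,g)\mapsto D\Phi(c)^{-1}g$ is continuous and tame. Then $\Phi$ is locally invertible, and its local inverses are smooth and tame.
\end{theorem}

\begin{theorem}[Coifman--Meyer \cite{CM}]\label{thm.CM}
A bounded operator on $L^2$ of a closed manifold belongs to $\Psi^0$ if and only if all its iterated commutators with smooth vector fields are bounded on $L^2$.
\end{theorem}

A function $g$ on $\R$ is a \emph{symbol of order $\rho$} if $|g^{(j)}(s)|\le C_j\jb s^{\rho-j}$ for all $j$. An operator \emph{has order $\mu$} if it maps $H^{\sigma+\mu}(\Gamma)$ to $H^\sigma(\Gamma)$ for every $\sigma$. The next lemma is a version of the commutator expansion familiar from scattering theory.

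\begin{lemma}\label{lem.fc}
A symmetric $\Theta\in\Psi^{1/2}$ is essentially self-adjoint on $C^\infty(\Gamma)$. If $g$ is a symbol of integer order $\rho\ge0$, then $g(\Theta)$ has order $\rho/2$. If $K\in\Psi^\mu$ and $\ell\ge\rho+2$, then
\begin{equation}\label{expand}
g(\Theta)K-\sum_{j<\ell}\frac1{j!}\ad_\Theta^j(K)\,g^{(j)}(\Theta)\quad\text{has order }\mu-\frac\ell2.
\end{equation}
If $\Theta$ depends smoothly on $t$, the same holds with $\mu=1$ for $K\in\D_t+\Psi^1$. Each operator norm is bounded in terms of finitely many seminorms of $g$, $K$, $\Theta$ and $\D_t\Theta$.
\end{lemma}

\begin{proof}
The equation $\D_su=i\Theta u$ is solvable in every $H^\sigma$ and conserves the $L^2$ norm. This gives a unitary group that preserves $C^\infty$, and hence essential self-adjointness. Since $[\Lambda^\sigma,\Theta]\in\Psi^{\sigma-1/2}$, we have $|\frac d{ds}\norm u_{H^\sigma}|\le C\norm u_{H^{\sigma-1/2}}$. By induction on $2\sigma\in\mathbb N$, interpolation and duality, the norm of $e^{is\Theta}$ on each $H^\sigma$ grows at most polynomially in $s$.

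For $g\in C_c^\infty$, write $g(\Theta)=\int\hat g(s)e^{is\Theta}ds$ and $e^{is\Theta}K=K(s)e^{is\Theta}$, where $K(s)=e^{is\Theta}Ke^{-is\Theta}$. Taylor's formula for $K(s)$ shows that the operator in \eqref{expand} equals
\[
\int_\R\int_0^1(is)^\ell\hat g(s)\frac{(1-\tau)^{\ell-1}}{(\ell-1)!}\,e^{i\tau s\Theta}\ad_\Theta^\ell(K)\,e^{i(1-\tau)s\Theta}\,d\tau\,ds.
\]
Here $\ad_\Theta^\ell(K)\in\Psi^{\mu-\ell/2}$, also when $K$ contains $\D_t$. For $\ell\ge\rho+2$, all derivatives of $g^{(\ell)}$ are bounded in $L^1$ by symbol seminorms of order $\rho$. So $s^\ell\hat g(s)$ decreases rapidly, with bounds in terms of these seminorms. This proves \eqref{expand} for $g\in C_c^\infty$. For general $g$, multiply by cutoffs on growing intervals. These products are bounded as symbols, and we may pass to the limit on smooth functions, which lie in the domain of every power of $\Theta$.

For $\rho=0$, apply \eqref{expand} with $K=\Lambda^\sigma$ and $\ell=2$. Induction on $2\sigma\in\mathbb N$ shows that $g(\Theta)$ is bounded on $H^\sigma$. Interpolation and duality give all $\sigma$. For $\rho>0$, factor $(s+i)^\rho$ out of $g$.
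\end{proof}

\begin{lemma}\label{lem.ops}
Let $K$ be a fixed sum of products of $A$, $\PP$, $E$, $\gamma$ and their iterated commutators with $\D_t$ and $X$. If the sequence $d_i$ is large enough, then $\Psi^0\subset\cB$ continuously, and the following hold.
\begin{enumerate}
\item[(i)] $\ad^IK\in\cB$ for all $I$. For fixed $I$ and $j$, $\norm{\ad^IK}_{[j]}$ is bounded on a small enough $\U$.
\item[(ii)] $\norm{\ad^IK}_{L^2\to L^2}+\norm{\ad^IR}_{H^2\to L^2}\le C_I\norm c_{|I|+r}$.
\item[(iii)] $\norm{(\D_t^iK)z}_{H^l}\le C_{i,l}\big(\norm c_{i+r}\norm z_{H^l}+\norm c_{i+l+r}\norm z_{L^2}\big)$. The same holds for $R$, with $\norm z_{H^{l+2}}$ in place of $\norm z_{H^l}$.
\end{enumerate}
In {\rm(ii)} and {\rm(iii)}, $r$ and $\U$ do not depend on $I$, $i$ or $l$.
\end{lemma}

\begin{proof}
Let $V$ be $\D_t$ or a tangential field. Then $V\nb\psi=\nb V\psi+M\nb\psi$ for a matrix function $M$. The formal adjoint of $V$ for the measure $J\,dy\,dt$ is $-V-\beta$ for a function $\beta$. Both $M$ and $\beta$ are linear in $V$ and its first derivatives, and involve two derivatives of $x$. It follows that $(1-\Pi)V\Pi=(1-\Pi)M\Pi$. Combining this with its adjoint, we obtain
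\begin{equation}\label{cPi}
[V,\Pi]=(1-\Pi)M\Pi+\Pi(M^{\mathsf T}+\beta)(1-\Pi).
\end{equation}
The same formula holds for $\Pi_0$, because $V$ preserves the condition $\psi|_\Gamma=0$.

Next, $[V,\mathcal H]h$ vanishes on $\Gamma$, and $\Pi_0\nb\mathcal H=0$. So $\nb[V,\mathcal H]h=\Pi_0(V-M)\nb\mathcal Hh$, and therefore
\begin{equation}\label{cT}
[V,\cT]=\big((1-\Pi_0)M-[V,\Pi_0]\big)\cT+\cT\Lambda^{1/2}[V,\Lambda^{-1/2}].
\end{equation}
Taking adjoints gives a formula of the same kind for $\gamma$. For $L=\gamma\cT+\pi$, we have $[V,L^{-1}]=-L^{-1}[V,L]L^{-1}$. The same identities hold in the vacuum, with $V$ extended so as to vanish near the wall. They cover $\DN$ and $\DN_v^{-1}$, because $\gamma\cT=\Lambda^{-1/2}J_\Gamma\DN\Lambda^{-1/2}$, and likewise in the vacuum.

Call $\Pi$, $\Pi_0$, $\cT$, $\gamma$, $L^{-1}$ and their vacuum analogues the basic operators. They are uniformly bounded on $L^2$, by their variational definitions. The tame estimates for the Dirichlet and Neumann problems \cite[II.3.3]{Ham} give (iii) for them with $i=0$.

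By \eqref{cPi} and \eqref{cT}, every iterated commutator of $K$ is a finite sum of products of three kinds of factors: basic operators, multiplications by derivatives of the coefficients and of the vector fields, and operators of order $0$ formed from $\pi$, $\Lambda^{\pm1/2}$ and their commutators with vector fields. The same is true for $R$, except that each product may also contain two first order factors, formed from $Y$, $a$, $J_\Gamma$ and $\Lambda^{\pm1/2}$.

An $i$-fold commutator of a pseudodifferential operator with vector fields is bounded, between the fixed Sobolev spaces used here, in terms of finitely many derivatives of those fields. Their number depends only on $i$. This determines $d_i$, and proves (i) and the inclusion $\Psi^0\subset\cB$.

For (ii) and (iii), each commutation with $S_i$ or $\D_t$ either differentiates one coefficient once or introduces factors that depend on a fixed number of derivatives of $c$. So the products in $\ad^IK$ and $\ad^IR$ are bounded by $C\prod_\nu\norm c_{i_\nu+r}$ with $\sum_\nu i_\nu\le|I|$. Since $\norm c_r$ is bounded on $\U$, interpolation bounds this by $C\norm c_{|I|+r}$, which is (ii). The same count, with the $H^l$ bounds of the factors, gives (iii).
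\end{proof}

\end{document}
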